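\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
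\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Local Well-posedness of Planar Hydraulic Fractures with Zero Toughness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar crack driven through a three-dimensional elastic solid by a viscous fluid is described by a free boundary problem for a degenerate nonlocal parabolic equation. We prove that this problem is locally well-posed in the viscosity-dominated regime, where the toughness of the solid vanishes. The initial crack may have any smooth simply connected shape, and no symmetry or smallness is assumed. The front advances, and its speed is tied to the aperture by the classical two-thirds law. The linearized problem has order three inside the crack and order one at the front, and a displacement of the front has infinite elastic energy. We find a Hilbert space in which the singular coupling between front and aperture cancels exactly from the resolvent equation. This also shows that the straight front is linearly stable under perturbations of every wavelength.

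\vspace{1ex}
\noindent\textbf{Keywords:} Hydraulic fracture, free boundary, nonlocal thin-film equation, well-posedness, mixed-order problem, resolvent estimates\\
\textbf{AMS-Classification:} 35R35, 35K65, 35R11, 74R10, 76D08
\end{abstract}
\maketitle

\section{Introduction and main result}

Cracks driven by a pressurized viscous fluid occur in nature as magmatic dikes, and they are created on purpose to stimulate oil, gas and geothermal reservoirs. The standard model couples linear elasticity of the solid to lubrication flow in a crack that stays in a plane; see the review \cite{Det}. Energy is spent on breaking the solid and on viscous friction. When the second mechanism dominates, as it typically does at the field scale \cite{SD}, the toughness of the solid is set to zero. In suitable units the crack $\Omega(t)\subset\R^2$, its aperture $w$ and the net fluid pressure $p$ then satisfy
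\begin{subequations}\label{main}
\begin{align}
\partial_t w&=\Div(w^3\nabla p)+q &&\text{in }\Omega(t),\label{main-a}\\
p&=\Lambda w&&\text{in }\Omega(t),\label{main-b}\\
w^3\nabla p&=0,\qquad w=o(\varrho^{1/2})&&\text{on }\partial\Omega(t).\label{main-c}
\end{align}
\end{subequations}
Here $w>0$ in $\Omega(t)$ and $w=0$ outside, $\Lambda=(-\Delta)^{1/2}$ acts on $\R^2$, $q$ is the injection rate, and $\varrho$ is the distance to the front $\partial\Omega(t)$. The conditions \eqref{main-c} say that no fluid crosses the front and that the stress intensity factor vanishes. Formal asymptotics \cite{SS,Des} predict that the outer normal velocity $V$ of the front obeys
\begin{equation}\label{tip}
w=(\alpha+o(1))\varrho^{2/3},\qquad V=\frac c2\,\alpha^3,\qquad\text{where }c:=\frac{4}{9\sqrt3}.
\end{equation}
Simulators for cracks of general shape are built on this law \cite{PD}, and the proper formulation of the conditions at the front is discussed in \cite{DP}.

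Rigorous results are much scarcer. In one dimension, Imbert and Mellet constructed nonnegative weak solutions on a bounded interval without imposing a free boundary condition \cite{IM1}. They later constructed self-similar solutions with the behaviour \eqref{tip} \cite{IM2}. Weak solutions of related fractional thin-film equations on fixed domains, and their speed of propagation, are studied in \cite{DLST,ST}. These works do not give uniqueness or a law of motion for the front of a general solution. For the local analogue of \eqref{main}, the Navier-slip thin-film equation with zero contact angle, well-posedness near a travelling wave was proved by Giacomelli, Gnann, Kn\"upfer and Otto \cite{GGKO} in one dimension and by Gnann and Petrache \cite{GP} in two.

We know of no earlier well-posedness result for the two-dimensional free boundary problem \eqref{main}, even for nearly straight or nearly circular fronts. Our aim is to prove one for cracks of arbitrary smooth simply connected shape. The main obstacle is already present for a straight front.

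\subsection{The straight front}
The function $w=(x_1+ct/2)_+^{2/3}$ is a travelling wave solution of \eqref{main} with $q=0$. In the moving frame, a small perturbation $\eta$ of the aperture satisfies
\begin{equation}\label{straight}
\partial_t\eta=c\,\partial_1\eta+\Div(x_1^2\nabla\Lambda\eta)\qquad\text{in }\R^2_+=\{x_1>0\}.
\end{equation}
Since $\Lambda(x_1)_+^z=z\cot(\pi z)x_1^{z-1}$ for $x_1>0$, the right-hand side maps $x_1^z$ to $-zG(z)x_1^{z-1}$, where
\begin{equation}\label{G}
G(z):=z(1-z)\cot(\pi z)-c,\qquad G(-\tfrac13)=0.
\end{equation}
The root $-\frac13$ corresponds to a displacement of the front and must be admitted. There is a second root $z_0\approx0.1387$, known from the small-toughness asymptotics in \cite{GD}, which \eqref{main-c} forbids. Finite elastic energy would make the opposite choice, because $x_1^{z_0}$ is locally in $H^{1/2}$ and $x_1^{-1/3}$ is not. So the energy method is not available. Moreover, \eqref{straight} has order three in the interior but scales like an equation of order one at the front. For perturbations that vary along the front it becomes a Wiener--Hopf problem with variable coefficients, and there is no algebraic Lopatinskii--Shapiro determinant to check.

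\subsection{Main results}
\begin{assumption}\label{ass}
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item $\Omega_0\subset\R^2$ is a bounded simply connected domain with $C^\infty$-boundary. We fix $\varrho\in C^\infty(\overline{\Omega_0})$ that is positive in $\Omega_0$ and equals the distance to $\partial\Omega_0$ near $\partial\Omega_0$.
\item $w_0=\alpha_0\varrho^{2/3}$ with a strictly positive $\alpha_0\in C^\infty(\overline{\Omega_0})$.
\item $q\in C^1([0,1];C^\infty(\R^2))$ is supported in a fixed compact subset $\Sigma$ of $\Omega_0$.
\end{enumerate}
\end{assumption}

We describe cracks near $(\Omega_0,w_0)$ on the unit disc $B$. Let $d=1-|x|^2$, let $\gamma$ be the trace on $\partial B$, and let $h^\sharp$ be the harmonic extension of a function $h$ on $\partial B$. Fix a conformal map $\Phi_0\colon B\to\Omega_0$; it extends to a smooth diffeomorphism of the closures. Fix $\nu\in C^\infty(\overline B;\R^2)$ that vanishes near $\Phi_0^{-1}(\Sigma)$ and equals the outer unit normal of $\Omega_0$ at $\Phi_0(x)$ for $|x|=1$. A pair $(h,v)$ determines a crack and an auxiliary function $\Gamma$ by
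\begin{equation}\label{param}
\Phi=\Phi_0+h^\sharp\nu,\quad\Omega=\Phi(B),\quad w\circ\Phi=d^{2/3}v,\quad\Gamma=-\big(\tfrac23v\nabla d+d\nabla v\big)\cdot(\nabla\Phi)^{-1}\nu .
\end{equation}
The initial crack corresponds to $(0,v_0)$ with a smooth $v_0>0$. Its function $\Gamma_0$ is smooth and has the same trace as $e:=\frac43v_0/|\Phi_0'|>0$. We merge $h$ and $v$ into the single unknown
\begin{equation}\label{u}
u=d(v-v_0)+\Gamma_0h^\sharp,\qquad\text{so that}\quad h=\gamma(u/e),\quad v=v_0+(u-\Gamma_0h^\sharp)/d .
\end{equation}
With $L^2_*=L^2(B,d^{1/3}\dd x)$ we define the Hilbert spaces
\[
X_0=\{f: f,\nabla f\in L^2_*\},\qquad X_1=\{u\in X_0:\nabla^2u,\ d\nabla^3u,\ d^2\nabla^4u\in L^2_*\}.
\]
Let $u=\sum_{l\in\mathbb Z}u_l$ be the Fourier series in the polar angle. We write $\bX_i$ for the space of all $u$ with $\|u\|_{\bX_i}:=\sum_l\|u_l\|_{X_i}<\infty$. Note that $C^\infty(\overline B)\subset\bX_1$.

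\begin{theorem}[Local well-posedness]\label{thm:main}
Let Assumption \ref{ass} hold. There are $T,r>0$ with the following property. For every real $u_0\in\bX_1$ with $\|u_0\|_{\bX_1}\le r$, problem \eqref{main} has a unique solution of the form \eqref{param}--\eqref{u} with
\[
u\in C([0,T];\bX_1)\cap C^1([0,T];\bX_0),\qquad u(0)=u_0 .
\]
The choice $u_0=0$ gives the initial crack $(\Omega_0,w_0)$. The map $u_0\mapsto u\in C([0,T];\bX_1)$ is Lipschitz continuous. The front is a $C^{1,1/3}$-curve, its normal velocity is continuous and strictly positive, and \eqref{tip} holds at every point of it.
\end{theorem}

\begin{remark}
Since $V>0$, the crack never closes, so the irreversibility of fracture is respected. The flux condition in \eqref{main-c} holds as an $L^2$-limit along the curves $\Phi(\{|x|=s\})$, $s\to1$. The theorem is local in time, and it does not cover point sources, leak-off or a fluid lag.
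\end{remark}

The proof rests on the following result for \eqref{straight}, written in the variable $u=x_1^{1/3}\eta$. Put
\[
L_+u=x_1^{1/3}\big(c\,\partial_1+\Div x_1^2\nabla\Lambda\big)(x_1^{-1/3}u),
\]
and let $\|\cdot\|_*$ be the norm of $L^2(\R^2_+,x_1^{1/3}\dd x)$. Let $\dot X_0$ be the completion of $C_c^\infty(\overline{\R^2_+})$ with respect to $\|\nabla u\|_*$.

\begin{theorem}[Linear stability of the straight front]\label{thm:flat}
For $\re\lambda\ge0$, $\lambda\ne0$, there is a linear operator $\cR(\lambda)$ on $\dot X_0$ such that $u=\cR(\lambda)f$ solves $\lambda u-L_+u=f$ in $\R^2_+$ and
\begin{equation}\label{flat-est}
|\lambda|\,\|\nabla u\|_*+\sum_{j=0}^2\|x_1^j\nabla^{2+j}u\|_*\le C\|\nabla f\|_*,
\end{equation}
with $C$ independent of $\lambda$. For $u\in C_c^\infty(\overline{\R^2_+})$ we have $\cR(\lambda)(\lambda-L_+)u=u$ and
\[
\re\int_{\R^2_+}x_1^{1/3}\,\nabla L_+u\cdot\nabla\bar u\dd x\le0 .
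\]
\end{theorem}

\noindent\textbf{Structure of the proof of the main results:}
We rely on a Hilbert space resolvent estimate, as do Abels and Chen \cite{AC}, who treat a diffuse interface model of mixed order to which the Agmon--Douglis--Nirenberg theory does not apply. They test the resolvent equation in a Hilbert space chosen so that the highest-order cross-couplings cancel exactly, and they deduce the evolution theory from the resulting bound. In our problem the coupled quantities are the front mode $x_1^{-1/3}$ and the remaining aperture. The right space turns out to be $\dot X_0$. In it, the contribution of the front mode cancels a residue produced by the remaining aperture (Lemma \ref{lem:cancel}). What is left is diagonal for the Kontorovich--Lebedev transform on the line $\re z=\frac12$, and its sign can be read off. In one dimension, coercivity is obtained in a similar way from Mellin symbols in \cite{GGKO}.

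The space $X_1$ does not control the slope of the front. We therefore sum the angular modes in $\ell^1$, a device familiar from the Muskat problem \cite{CCGS}. The transformed equation is fully nonlinear. For existence we use the theory with H\"older continuous sources from \cite{Lun}, in place of the $L^p$-multiplier theorem used in \cite{AC}.

Section \ref{sec:prelim} collects function spaces and auxiliary results. In Section \ref{sec:lwp} we first derive Theorem \ref{thm:main} from two propositions. We then prove the analyticity of the nonlinear operator, the resolvent estimate for the straight front, and its extension to curved fronts.

\section{Notation and Preliminaries}\label{sec:prelim}

Function spaces are complex, $\langle l\rangle=(1+|l|^2)^{1/2}$, and $a\lesssim b$ means $a\le Cb$. Functions to which $\Lambda$ is applied are extended by zero. We write $R_\theta f(x)=f(e^{i\theta}x)$ and call $f$ a \emph{pure mode} of index $l$ if $R_\theta f=e^{il\theta}f$. The Hardy--Littlewood maximal operator $M$ is bounded on $L^2_*$ and on its half-plane analogue, because the weights belong to the class $A_2$ \cite[Chapter 7]{Duo}.

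For a point $x_0$ of a domain, $\delta$ denotes a quarter of its distance to the boundary and $Q=B(x_0,\delta)$. We write $[f]_Q$ for the quadratic mean of $f$ over $Q$. By Fubini's theorem, the $L^2_*$-norms of $f$ and of $x_0\mapsto[f]_Q$ are equivalent.

\textbf{Weighted spaces:} Let
\[
\cK^m=\{g:d^j\nabla^jg\in L^2_*\text{ for }0\le j\le m\},\qquad Y^m=\{f\in L^2_*:\nabla f\in\cK^m\}.
\]
Thus $X_0=Y^0$. Let $\cM$ be the Banach algebra of pointwise multipliers of $X_0$. For $H\in C^4(B)$ put
\[
\mu_H(s)=\sup_{d(x)\ge s}\sum_{j=1}^4d^{j-1}|\nabla^jH(x)|,\qquad\|H\|_{\cG}=\|H\|_\infty+\Big(\int_0^1\mu_H(s)^2s^{1/3}\dd s\Big)^{1/2},
\]
and $\omega_H(s)=\int_0^{\min(s,1)}\mu_H$. The space $\cG$ consists of all $H$ with finite norm.

\begin{lemma}\label{lem:spaces}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $C^\infty(\overline B)$ is dense in $X_i$ and $\bX_i$, and its elements are multipliers of these spaces.
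\item The traces $\gamma\colon Y^m\to H^{1/3}(\partial B)$ and $\gamma\colon X_1\to H^{4/3}(\partial B)$ are bounded, and $h\mapsto h^\sharp$ is a bounded right inverse of both.
\item Let $\gamma f=0$. Then $\|f/d\|_{\cK^{m+1}}\lesssim\|f\|_{Y^m}$ and $\|f/d\|_{Y^3}\lesssim\|f\|_{X_1}$.
\item $\cG$ is a Banach algebra, and $|H(x)-H(y)|\lesssim\omega_H(|x-y|)$. For $h=e^{il\vartheta}$ we have $\|h^\sharp\|_\cG\lesssim\langle l\rangle^{1/3}$ and $\|\nabla h^\sharp\|_\cG\lesssim\langle l\rangle^{4/3}$.
\item $\|H\|_\cM+\|d\nabla H\|_\cM\lesssim\|H\|_\cG$. Pure modes satisfy $\|f\|_\cM+\|f\|_{C(\overline B)}\lesssim\|f\|_{Y^2}$, uniformly in the index.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), dilate and mollify, and note that the modes of a smooth function decay rapidly in every $C^N$-norm. Assertion (ii) and the bounds in (iv) are checked mode by mode, using
\[
\langle l\rangle^{2/3}|f(0)|^2\lesssim\int_0^1s^{1/3}\big(|f'|^2+\langle l\rangle^2|f|^2\big)\dd s,\qquad d^{j-1}|\nabla^j(e^{il\vartheta})^\sharp|\lesssim\langle l\rangle e^{-|l|d/4}\quad(j\ge1).
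\]
In (iii), near $\partial B$ the quotient $f/(1-|x|)$ is the mean of $-\partial_rf$ over a radial segment. Hardy's inequality bounds this mean and, if $f\in X_1$, its gradient. Higher derivatives follow by differentiating $f=d\cdot(f/d)$.

Since $\mu_H$ is nonincreasing, $s\mu_H(s)\le\omega_H(s)\lesssim\|H\|_\cG$, and Leibniz' rule shows that $\cG$ is an algebra. The modulus of continuity is obtained by moving $x$ and $y$ inwards by a distance comparable to $|x-y|$. Finally, $s^{-1/3}$ is integrable at $0$, so that
\begin{equation}\label{sup}
\int_0^{2\pi}\sup_{1/2<r<1}|g(re^{i\vartheta})|^2\dd\vartheta\lesssim\|g\|_{X_0}^2 .
\end{equation}
Hence a bounded function is in $\cM$ if its gradient is bounded on $B(0,\frac34)$ and dominated elsewhere by a radial function in $L^2_*$. This gives (v), because $|f|$ and $|\nabla f|$ are radial for a pure mode and $H^3\subset C^1$ locally.
\end{proof}

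\textbf{Nonlocal operators:} The first lemma is a special case of the action of classical pseudodifferential operators on polyhomogeneous conormal distributions \cite[Section 18.2]{Hor}.

\begin{lemma}\label{lem:conormal}
Let $O\subset\R^2$ be a smooth domain with defining function $\varrho>0$. Let $m\in C^\infty(\R^2\setminus\{0\})$ be even and homogeneous of degree one, $z\in\{-\frac13,\frac23\}$ and $f\in C_c^\infty(\overline O)$. Then $m(D)(\varrho^zf)=\varrho^{z-1}f_1+f_2$ in $O$, with $f_1,f_2\in C^\infty(\overline O)$ and $f_1=z\cot(\pi z)\,m(\nabla\varrho)f$ on $\partial O$.
\end{lemma}

For $\zeta\in\C^2$ put $\zeta^2=\zeta_1^2+\zeta_2^2$ and $k(\zeta)=\zeta/(2\pi(\zeta^2)^{3/2})$. We call a $\C^2$-valued Lipschitz map $\Phi$ on a disc \emph{admissible} if $\re(\Phi(x)-\Phi(y))^2\ge c_0|x-y|^2$ for some $c_0>0$. This is an open condition on $\nabla\Phi\in L^\infty$. For such $\Phi$ let
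\[
T_\Phi g(x)=\mathrm{p.v.}\int k(\Phi(x)-\Phi(y))\cdot g(y)\dd y .
\]
Writing $\Lambda$ in terms of Riesz transforms, we obtain for real orientation preserving $\Phi$
\begin{equation}\label{riesz}
(\Lambda w)\circ\Phi=T_\Phi\big(\cof\nabla\Phi\,\nabla(w\circ\Phi)\big).
\end{equation}

\begin{lemma}\label{lem:local}
For admissible $\Phi\in C^5(\overline{B(0,2)})$, the operator $T_\Phi\colon H^3_0(B(0,2))\to H^3(B(0,1))$ is bounded and depends holomorphically on $\Phi$. Its norm and its Lipschitz constant with respect to $\nabla\Phi\in C^4$ are controlled by $c_0$ and $\|\nabla\Phi\|_{C^4}$.
\end{lemma}

\begin{proof}
Substitute $y=x-z$ and differentiate at fixed $z$. For $|\beta|\le3$,
\[
\partial_x^\beta k(\Phi(x)-\Phi(x-z))=\partial_x^\beta k(\nabla\Phi(x)z)+O(|z|^{-1}).
\]
The first kernel is odd, homogeneous of degree $-2$ in $z$, and $O(|z|^{-2})$ uniformly in $x$. It is bounded on $L^2$ by the method of rotations \cite[Chapter 4]{Duo}. The remainder is integrable. The kernel is holomorphic in $\Phi$, and Cauchy's estimate gives the Lipschitz bound.
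\end{proof}

\textbf{Summation of modes:} The next lemma is a variant of the Wiener--L\'evy theorem.

\begin{lemma}\label{lem:wiener}
Let $\cN$ be a holomorphic map from the ball $\{\|u\|_{\bX_1}<r_0\}$ into $X_0$. Assume that $\theta\mapsto R_\theta\cN(R_{-\theta}u)$ is $C^4$ and that its derivatives up to order four are bounded uniformly in $u$. Then $\cN$ is holomorphic from a smaller ball into $\bX_0$. On that ball $\cN'(u)$ extends to an element of $L(X_1,X_0)$ that depends continuously on $u$. Moreover, $\theta\mapsto R_\theta\cN'(0)R_{-\theta}$ is $C^2$ with values in $L(X_1,X_0)$.
\end{lemma}

\begin{proof}
Let $\cN_k(u)$ be the $k$-th Fourier coefficient of $\theta\mapsto R_\theta\cN(R_{-\theta}u)$. Then $\cN=\sum_k\cN_k$ and $\|\cN_k(u)\|_{X_0}\lesssim\langle k\rangle^{-4}$. By Cauchy's estimate and polarization, the $n$-linear Taylor coefficient $T_{k,n}$ of $\cN_k$ at $0$ has norm at most $C\langle k\rangle^{-4}(3/r_0)^n$. It maps pure modes of indices $l_1,\dots,l_n$ to a pure mode of index $k+\sum l_j$. Hence it has the same bound as a map $\bX_1^n\to\bX_0$ and, by orthogonality, as a map $\bX_1^{n-1}\times X_1\to X_0$. Now sum over $k$ and $n$. The last claim follows from $R_\theta T_{k,1}R_{-\theta}=e^{ik\theta}T_{k,1}$.
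\end{proof}

\textbf{The Kontorovich--Lebedev transform:} Let $K_z$ and $I_z$ be the modified Bessel functions. With $\mathfrak B=(x\partial_x)^2-x^2$ we have
\begin{equation}\label{bessel}
\mathfrak BK_z=z^2K_z,\qquad 2K_z'=-K_{z-1}-K_{z+1},\qquad \frac{2z}xK_z=K_{z+1}-K_{z-1}.
\end{equation}
The transform $\check\varphi(z)=\int_0^\infty\varphi K_z\dd x/x$ extends to $L^2(\dd x/x)$ for $z\in i\R$ and satisfies Parseval's identity \cite{Yak}
\begin{equation}\label{parseval}
\int_0^\infty\varphi\psi\,\frac{\mathrm dx}x=\int_{i\R}\check\varphi\check\psi\dd\sigma,\qquad\mathrm d\sigma=-\pi^{-2}z\sin(\pi z)\dd\tau,\quad z=i\tau .
\end{equation}
For $\varphi\in C_c^\infty(0,\infty)$, the function $\check\varphi$ is even and entire, and $e^{\pi|\im z|/2}\check\varphi(z)$ decays rapidly in vertical strips. Apply \eqref{parseval} to $\varphi/x$ and $\bar\varphi$, use the last identity in \eqref{bessel}, and shift the contour by $\frac12$. This yields Lebedev's formula
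\begin{equation}\label{lebedev}
\int_0^\infty|\varphi|^2\frac{\mathrm dx}{x^2}=\frac1{\pi^2}\int_\R\cosh(\pi\tau)\,|\check\varphi(\tfrac12+i\tau)|^2\dd\tau .
\end{equation}

\textbf{Fully nonlinear parabolic equations:} We use the following form of a classical result.

\begin{theorem}[cf. {\cite[Section 8.1]{Lun}}]\label{thm:lunardi}
Let $D\hookrightarrow X$ be densely embedded Banach spaces and $S\in C^1([0,1];X)$. Let $\cN$ be holomorphic from a neighbourhood $\cU$ of $0\in D$ into $X$. Assume that $\lambda-\cN'(0)\colon D\to X$ has a uniformly bounded inverse for $\re\lambda\ge\lambda_0$. Then there are $T,r>0$ such that $u'=\cN(u)+S$, $u(0)=u_0$, has a solution in $C([0,T];\cU)\cap C^1([0,T];X)$ whenever $\|u_0\|_D\le r$. This solution depends on $u_0$ Lipschitz continuously in $C([0,T];D)$.
\end{theorem}

\section{The local well-posedness of the crack problem}\label{sec:lwp}

\subsection{Proof of Theorem \ref{thm:main}}
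We first write \eqref{main-a}--\eqref{main-b} as an evolution equation for $u$. Let $J=\det\nabla\Phi$ and
\begin{equation}\label{F}
\begin{gathered}
P=d^{4/3}\nabla T_\Phi\big(\cof\nabla\Phi\,\nabla(d^{2/3}v)\big),\qquad Z=v^3J(\nabla\Phi^T\nabla\Phi)^{-1}P,\\
F(u)=J^{-1}\big(\tfrac23\nabla d\cdot Z+d\Div Z\big).
\end{gathered}
\end{equation}
By \eqref{riesz} and the chain rule, a real $u$ satisfies
\begin{equation}\label{chain}
d^{1/3}\Div(w^3\nabla\Lambda w)\circ\Phi=F(u),\qquad d^{1/3}(\partial_tw)\circ\Phi=\partial_tu+(\Gamma-\Gamma_0)\partial_th^\sharp .
\end{equation}
For small $u$ we have $q\circ\Phi=q\circ\Phi_0$, by the choice of $\nu$. Put $S=d^{1/3}q\circ\Phi_0$. Taking traces in \eqref{main-a} gives $(\gamma\Gamma)\,\partial_th=\gamma F(u)$. Hence \eqref{main-a}--\eqref{main-b} is equivalent to
\begin{equation}\label{evol}
\partial_tu=\cN(u)+S,\qquad\cN(u):=F(u)-(\Gamma-\Gamma_0)\Big(\gamma\,\frac{F(u)}{e+\Gamma-\Gamma_0}\Big)^{\!\sharp}.
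\end{equation}
Let $\cL=\cN'(0)$. The theorem follows from the next two propositions.

\begin{proposition}\label{prop:N}
The map $\cN$ satisfies the hypotheses of Lemma \ref{lem:wiener}. Moreover, $P$ is a holomorphic map from a ball around $0\in\bX_1$ into $Y^1$.
\end{proposition}

\begin{proposition}\label{prop:L}
There is $\lambda_0>0$ such that $\lambda-\cL$ is invertible for $\re\lambda\ge\lambda_0$, both from $X_1$ to $X_0$ and from $\bX_1$ to $\bX_0$. The inverses are bounded uniformly in $\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cU$ be a small ball around $0\in\bX_1$. Theorem \ref{thm:lunardi} gives a solution of \eqref{evol} in $\cU$ and the Lipschitz dependence on $u_0$.

Let $u_1,u_2$ be two solutions that agree at time $t_0$ and stay in $\cU$ on $[t_0,t_1]$. Their difference $z$ satisfies
\[
\partial_tz-\cL z=\int_0^1\big(\cN'(u_2+sz)-\cL\big)z\dd s .
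\]
By Lemma \ref{lem:wiener}, the right-hand side is bounded in $X_0$ by $\varepsilon\|z\|_{X_1}$, where $\varepsilon\to0$ as $\cU$ shrinks. Since $X_0$ is a Hilbert space, Proposition \ref{prop:L} and the theorems of Plancherel and Paley--Wiener give, as in \cite{dS},
\[
\|e^{-\lambda_0t}z\|_{L^2(t_0,t_1;X_1)}\le C\|e^{-\lambda_0t}(\partial_t-\cL)z\|_{L^2(t_0,t_1;X_0)} .
\]
Hence $z=0$ if $\cU$ is small enough. As $\cU$ is open, a continuation argument gives uniqueness in the whole class of the theorem. In particular, $u$ is real.

By Lemma \ref{lem:spaces}, $h\in C([0,T];C^{1,1/3})\cap C^1([0,T];C^{1/3})$, and both $v$ and $\nabla\Phi$ are continuous on $[0,T]\times\overline B$. For small $\cU$, the map $\Phi$ is a $C^1$-diffeomorphism and $v>0$. So the first relation in \eqref{tip} holds with
\[
\alpha=\gamma\big(v\,|(\nabla\Phi)^{-T}\nabla d|^{2/3}\big)>0 .
\]
The flux equals $d^{2/3}v^3(\nabla\Phi)^{-T}P$ with $P\in X_0$. By \eqref{sup} it vanishes at the front, which proves \eqref{main-c}.

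If $u$ is smooth, Lemma \ref{lem:conormal} shows that $w^2\nabla\Lambda w\to-\frac c2\alpha^3n$ at the front, where $n$ is the outer normal. This gives $(\nu\cdot n)\gamma F(u)=\frac c2\alpha^3\gamma\Gamma$. Both sides are continuous in $u\in\cU$, so the identity holds for all real $u\in\cU$. Therefore $V=(\nu\cdot n)\partial_th=\frac c2\alpha^3$.
\end{proof}

\subsection{Analyticity of \texorpdfstring{$\cN$}{N}}

\begin{proof}[Proof of Proposition \ref{prop:N}]
Let $\kappa=\gamma v$. Apply Lemma \ref{lem:spaces} to each mode and sum. It follows that $\nabla\Phi,\kappa^\sharp\in\cG$, $v\in Y^3$ and $v,d\nabla v\in\cM$ are bounded affine functions of $u\in\bX_1$. For small $u$, the map $\Phi$ is admissible and $J^{\pm1},(\nabla\Phi)^{-1}\in\cG$. We split
\[
\cof\nabla\Phi\,\nabla(d^{2/3}v)=d^{2/3}g+H\nabla d^{2/3},
\]
where
\[
g=\cof\nabla\Phi\Big(\nabla v+\frac23\,\frac{v-\kappa^\sharp}d\,\nabla d\Big)\in\cK^3,\qquad H=\kappa^\sharp\cof\nabla\Phi\in\cG .
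\]
For a function $p$ put $N(p)=\sum_{j=1}^3\delta^{j-2/3}[\nabla^jp]_Q$. Then $P=d^{4/3}\nabla p$ satisfies
\[
\delta^{-1}[P]_Q+[\nabla P]_Q+\delta[\nabla^2P]_Q\lesssim N(p).
\]
In both of the following steps, a cutoff function splits the integrand into a near part, supported in $B(x_0,2\delta)$, and a far part, supported outside $B(x_0,\frac32\delta)$.

\emph{The regular term.} Let $p=T_\Phi(d^{2/3}g)$. After rescaling, Lemma \ref{lem:local} bounds the contribution of the near part to $N(p)$ by $\sum_{j\le3}\delta^j[\nabla^jg]_{2Q}$. In the far part we have $d(y)\lesssim|y-x_0|$, and for $x\in Q$ and $1\le j\le3$,
\[
\delta^{j-1}|\nabla_x^jk(\Phi(x)-\Phi(y))|\lesssim|y-x_0|^{-3}.
\]
Its contribution is therefore at most
\[
C\delta^{1/3}\int_{|y-x_0|>\delta}|y-x_0|^{-7/3}|g(y)|\dd y\lesssim Mg(x_0).
\]
Integrating over $x_0$ gives $\|d^{4/3}\nabla p\|_{Y^1}\lesssim\|g\|_{\cK^3}$.

\emph{The singular term.} Let $p=T_\Phi(H\nabla d^{2/3})$. Define $p^0$ in the same way, with $\nabla\Phi$ and $H$ frozen at $x_0$. Then $p^0=m(D)d^{2/3}$ for an even symbol $m$ of degree one, which ranges over a bounded set of smooth symbols. Lemma \ref{lem:conormal} and the closed graph theorem show that $P^0=d^{4/3}\nabla p^0$ satisfies $|P^0|+|\nabla P^0|+d|\nabla^2P^0|\lesssim1$, uniformly in $x_0$.

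Put $\mu=\mu_H+\mu_{\nabla\Phi}$ and $\omega=\omega_H+\omega_{\nabla\Phi}$. On $2Q$, rescaled to unit size, $\nabla\Phi$ and $H$ differ from their frozen values by $O(\omega(\delta))$ in $C^4$. By Lemma \ref{lem:local}, the near part contributes $O(\omega(\delta)/\delta)$ to $N(p-p^0)$. In the far part, freezing changes the kernel bound above by the factor $\omega(|y-x_0|)$. Since $\int_{B\cap B(x_0,s)}d^{-1/3}\lesssim s^{5/3}$, we obtain altogether
\[
N(p-p^0)\lesssim\delta^{1/3}\int_\delta^4\omega(s)s^{-7/3}\dd s .
\]
Two applications of Hardy's inequality give
\[
\int_0^1\delta\Big(\int_\delta^4\omega(s)s^{-7/3}\dd s\Big)^2\mathrm d\delta\lesssim\int_0^4\omega(s)^2s^{-5/3}\dd s\lesssim\int_0^1\mu(s)^2s^{1/3}\dd s .
\]
Hence $d^{4/3}\nabla p$ is bounded in $Y^1$.

Thus $P$ is locally bounded in $Y^1$. It is holomorphic with values in $H^2_{\rm loc}$, hence with values in $Y^1$. By the product rule, $F(u)$ is a sum of products of the components of $P,d\nabla P\in X_0$ with elements of $\cM$ that depend holomorphically on $u$. Also $\Gamma\in\cM$, and $e+\Gamma-\Gamma_0$ is invertible in $\cM$ for small $u$. So $\cN$ is bounded and holomorphic with values in $X_0$.

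Finally, $R_\theta\cN R_{-\theta}$ is the operator $\cN$ built from the rotated data $R_\theta\Phi_0$, $R_\theta\nu$ and $R_\theta v_0$. These data are smooth, so the affine maps at the beginning of the proof depend smoothly on $\theta$ in the operator norm. All subsequent operations are holomorphic. This gives the required regularity in $\theta$.
\end{proof}

\subsection{Linearized System}
We first prove Theorem \ref{thm:flat} and then transfer it to $\cL$.

\subsubsection{Resolvent estimate}
After a Fourier transform in $x_2$ with dual variable $k\ne0$, the substitution $x=|k|x_1$ turns $L_+$ into $|k|L_1$. Here
\[
L_1u=x^{1/3}A_1(x^{-1/3}u),\qquad A_1\eta=c\eta'+(x^2p')'-x^2p,\qquad p=\Lambda_1\eta,\quad\Lambda_1=(1-\partial_x^2)^{1/2},
\]
on the half-line $x>0$. The corresponding spaces $H_0$ and $H_1$ have the norms
\[
\|u\|_{H_0}^2=\int_0^\infty x^{1/3}(|u'|^2+|u|^2)\dd x,\qquad\|u\|_{H_1}^2=\sum_{j=0}^2\sum_{i=0}^{2+j}\int_0^\infty x^{1/3+2j}|u^{(i)}|^2\dd x .
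\]
Since $H_0\subset L^2(x^{-2/3}\dd x)$, each $\varphi\in L^2(\mathrm dx/x^2)$ determines a unique $u_\varphi\in H_0$ by
\begin{equation}\label{test}
(f,u_\varphi)_{H_0}=\int_0^\infty x^{-1/3}f\,\bar\varphi\,\frac{\mathrm dx}x\qquad\text{for all }f\in H_0 .
\end{equation}
Equivalently, $u=u_\varphi\in H_0$ solves
\begin{equation}\label{neumann}
(x^{1/3}u')'=x^{1/3}u-x^{-4/3}\varphi,\qquad(x^{1/3}u')(0)=0 .
\end{equation}
In terms of $\eta=x^{-1/3}u$, the differential equation reads $(\frac19-\mathfrak B)\eta=\varphi$.

Write $b=\frac12+i\tau$. Let $\cV$ be the completion of $C_c^\infty(0,\infty)$ with respect to
\[
\|\varphi\|_\cV^2=\int_\R\langle\tau\rangle\cosh(\pi\tau)|\check\varphi(b)|^2\dd\tau .
\]
By \eqref{lebedev}, $\cV\subset L^2(\mathrm dx/x^2)$. On $\cV$ we define the form
\[
\fa(\varphi,\psi)=\frac1{\pi^2}\int_\R\cosh(\pi\tau)\,\frac{b\,G(b)}{\frac19-b^2}\,\check\varphi(b)\,\overline{\check\psi(b)}\dd\tau .
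\]

\begin{lemma}[Exact cancellation]\label{lem:cancel}
The form $\fa$ is bounded on $\cV$, and $\re\fa(\varphi,\varphi)\gtrsim\|\varphi\|_\cV^2$. For $\varphi\in\cV$ and $\psi\in C_c^\infty(0,\infty)$ we have, in the sense of distributions,
\begin{equation}\label{identity}
\int_0^\infty A_1(x^{-1/3}u_\varphi)\,\bar\psi\,\frac{\mathrm dx}x=-\fa(\varphi,\psi).
\end{equation}
\end{lemma}

\begin{proof}
On the line $\re b=\frac12$ we have $G(b)=-c-i(\frac14+\tau^2)\tanh\pi\tau$ and
\[
b\,\big(\tfrac19-\bar b^2\big)=-\Big(\frac5{72}+\frac{\tau^2}2\Big)+i\tau\Big(\tau^2+\frac{13}{36}\Big).
\]
Hence
\[
\big|\tfrac19-b^2\big|^2\re\frac{bG(b)}{\frac19-b^2}=c\Big(\frac5{72}+\frac{\tau^2}2\Big)+\Big(\frac14+\tau^2\Big)\Big(\tau^2+\frac{13}{36}\Big)\tau\tanh\pi\tau\gtrsim\langle\tau\rangle^5 .
\]
The modulus of the symbol is $O(\langle\tau\rangle)$. This proves the first assertion.

Next we compute $A_1K_z$ for $|\re z|<1$. In polar coordinates on the upper half-plane, the function $K_z(r)\sin(z(\pi-\vartheta))/\sin\pi z$ solves $\Delta U=U$. Its boundary values are $K_z$ on the positive axis and $0$ on the negative axis. As $\Lambda_1$ is the Dirichlet-to-Neumann operator of this equation, we get $\Lambda_1K_z=z\cot(\pi z)K_z/x$ for $x>0$. With $(x^2p')'-x^2p=x((xp)''-xp)$ and \eqref{bessel} it follows that
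\begin{equation}\label{three}
A_1K_z=\tfrac12\big(G(z)K_{z-1}+G(-z)K_{z+1}\big).
\end{equation}

The left-hand side of \eqref{identity} is the integral of $\eta=x^{-1/3}u_\varphi$ against a Schwartz function. By density we may therefore assume that $\varphi\in C_c^\infty(0,\infty)$. Let $\eta_1\in L^2(\mathrm dx/x)$ be the solution of $(\frac19-\mathfrak B)\eta_1=\varphi$. Then $\check\eta_1=\check\varphi/(\frac19-z^2)$ on $i\R$. The Green function is $I_{1/3}(\min(x,y))K_{1/3}(\max(x,y))$, so $\eta_1=\check\varphi(\frac13)I_{1/3}$ near $0$. The boundary condition in \eqref{neumann} requires $\eta$ to be a multiple of $I_{-1/3}$ near $0$. Since $K_{1/3}=\frac\pi{\sqrt3}(I_{-1/3}-I_{1/3})$, we conclude that
\[
\eta=\eta_1+\frac{\sqrt3}\pi\,\check\varphi(\tfrac13)\,K_{1/3}.
\]
The second term is the front mode. Let $\Psi$ be the transform of $\bar\psi$. By \eqref{three} and $G(-\frac13)=0$, the front mode contributes
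\begin{equation}\label{frontmode}
\frac{\sqrt3}{2\pi}\,G(\tfrac13)\,\check\varphi(\tfrac13)\,\Psi(\tfrac23)
\end{equation}
to the left-hand side of \eqref{identity}. By \eqref{parseval}, \eqref{three} and the symmetry $z\to-z$, the term $\eta_1$ contributes
\[
-\frac1{\pi^2}\int_\R z\sin(\pi z)\,G(z)\,\frac{\check\varphi(z)}{\frac19-z^2}\,\Psi(1-z)\dd\tau,\qquad z=i\tau .
\]
We move the contour to $\re z=\frac12$. The only pole crossed is $z=\frac13$. Its contribution is $-2\pi$ times the residue, that is,
\[
-2\pi\Big(-\frac1{\pi^2}\Big)\frac13\cdot\frac{\sqrt3}2\cdot\Big(-\frac32\Big)G(\tfrac13)\check\varphi(\tfrac13)\Psi(\tfrac23)=-\frac{\sqrt3}{2\pi}G(\tfrac13)\check\varphi(\tfrac13)\Psi(\tfrac23).
\]
This cancels \eqref{frontmode}. On the new line, $\sin\pi b=\cosh\pi\tau$ and $\Psi(1-b)=\overline{\check\psi(b)}$. So the remaining integral equals $-\fa(\varphi,\psi)$.
\end{proof}

\begin{lemma}[Regularity]\label{lem:reg}
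Let $\varphi\in L^2(\mathrm dx/x^2)$ and $u=u_\varphi$. If the distribution $f=L_1u$ on $(0,\infty)$ belongs to $H_0$, then $\|u\|_{H_1}\lesssim\|f\|_{H_0}+\|\varphi\|_{L^2(\mathrm dx/x^2)}$.
\end{lemma}

\begin{proof}
Each norm shown below to be finite is bounded by the right-hand side. Put $\eta=x^{-1/3}u$. By \eqref{neumann} and Hardy's inequality,
\begin{equation}\label{start}
\int_0^2\big(x^{-8/3}|u-u(0)|^2+x^{-2/3}|u'|^2+x^{4/3}|u''|^2\big)\dd x<\infty ,
\end{equation}
and $x^{1/2}\eta\in H^2(\varepsilon,\infty)$ for every $\varepsilon>0$.

\emph{Step 1: away from $0$.} The tempered distribution $p=\Lambda_1\eta$ satisfies
\[
(1-\partial_x^2)(xp)=(c\eta'-x^{-1/3}f)/x\qquad\text{for }x>0,
\]
and the right-hand side lies in $x^{-3/2}H^1(\varepsilon,\infty)$. The operators $(1-\partial_x^2)^{-1}$ and $\Lambda_1^{-1}$ have their usual mapping properties on polynomially weighted Sobolev spaces. Their kernels are smooth off the diagonal and decay exponentially. Using cutoff functions we obtain first $x^{5/2}p\in H^3(\varepsilon,\infty)$ and then $x^{5/2}\eta\in H^4(\varepsilon,\infty)$, for every $\varepsilon>0$. This controls the $H_1$-norm away from $0$.

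\emph{Step 2: comparison with $k=0$.} Let $A_0\eta=c\eta'+(x^2(\Lambda_0\eta)')'$ with $\Lambda_0=|\partial_x|$, and define $L_0$ accordingly. Let $\chi$ be a cutoff function supported in $[0,2)$ and equal to $1$ on $[0,1]$. We claim that
\begin{equation}\label{g}
g:=(L_0(\chi u))'\in L^2(x^{1/3}\dd x)\cap L^2(x^{4/3}\dd x).
\end{equation}
By Step 1, $g\in L^2_{\rm loc}(0,\infty)$, and $g=O(x^{-8/3})$ at infinity. On $(0,\frac12)$ we have
\[
A_0(\chi\eta)=x^{-1/3}f-A_1((1-\chi)\eta)-\big(x^2\partial_x(\Lambda_1-\Lambda_0)(\chi\eta)\big)'+x^2\Lambda_1(\chi\eta).
\]
The second term is $x$ times a smooth function. For the last two, let $\mathcal W$ be the space of all $y$ with $(x\partial_x)^jy\in L^2(\R)$ for $j\le2$. By \eqref{start}, $\chi\eta\in\mathcal W$. The symbols $m$ of $\partial_x(\Lambda_1-\Lambda_0)$, $\Lambda_1^{-1}$ and $\partial_x\Lambda_1^{-1}$ have bounded derivatives $(\xi\partial_\xi)^jm$, so these operators preserve $\mathcal W$. Since $\Lambda_1=\Lambda_1^{-1}-\partial_x^2\Lambda_1^{-1}$, the last two terms are sums of expressions $xy$, $x^2y$ and $x^2y'$ with $y\in\mathcal W$. After multiplication by $x^{1/3}$, their derivatives lie in $L^2(0,\frac12)$. This proves \eqref{g}.

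\emph{Step 3: Mellin transform.} Let $\hat g(\zeta)=\int_0^\infty x^{1-\zeta}g\dd x$. The two spaces in \eqref{g} correspond to the lines $\re\zeta=\frac43$ and $\re\zeta=\frac56$, and $\hat g$ is holomorphic between them. We have $L_01=0$ by \eqref{G}. By \eqref{start}, $\chi u-u(0)$ is a superposition of the powers $x^\zeta$ with $\re\zeta=\frac56$. Using $L_0x^\zeta=-(\zeta-\frac13)G(\zeta-\frac13)x^{\zeta-1}$, we find
\begin{equation}\label{mellin}
\widehat{(\chi u)''}(\zeta)=-\frac{\zeta}{(\zeta-\frac13)\,G(\zeta-\frac13)}\,\hat g(\zeta)\qquad\text{on }\re\zeta=\tfrac56 .
\end{equation}
For $z=s+i\tau$ with $\frac12\le s\le1$,
\[
\re\big(z(1-z)\cot\pi z\big)=\frac{(s(1-s)+\tau^2)\sin2\pi s-(2s-1)\tau\sinh2\pi\tau}{\cosh2\pi\tau-\cos2\pi s}\le0 .
\]
The singularity at $z=1$ is removable. So $\re G\le-c$ in this strip, and $|G(z)|\gtrsim\langle\tau\rangle^2$ there. The multiplier in \eqref{mellin} is therefore holomorphic and $O(\langle\zeta\rangle^{-2})$ for $\frac56\le\re\zeta\le\frac43$. Moving to the line $\re\zeta=\frac43$ gives $(x\partial_x)^j(\chi u)''\in L^2(x^{1/3}\dd x)$ for $j\le2$.
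\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\re\lambda\ge0$ and $f\in H_0$. By Lemma \ref{lem:cancel} and the Lax--Milgram lemma, there is a unique $\varphi\in\cV$ with
\begin{equation}\label{weak}
\lambda(u_\varphi,u_\psi)_{H_0}+\fa(\varphi,\psi)=(f,u_\psi)_{H_0}\qquad\text{for all }\psi\in\cV .
\end{equation}
Put $u=u_\varphi$ and take $\psi=\varphi$. The real part gives $\|\varphi\|_\cV^2\lesssim\|f\|_{H_0}\|u\|_{H_0}$, and the modulus then gives $|\lambda|\|u\|_{H_0}\lesssim\|f\|_{H_0}$. Since $\|u\|_{H_0}\lesssim\|\varphi\|_\cV$, we also have $\|\varphi\|_\cV\lesssim\|f\|_{H_0}$. By \eqref{test} and \eqref{identity}, equation \eqref{weak} means that $\lambda u-L_1u=f$. Lemma \ref{lem:reg} now yields
\begin{equation}\label{halfline}
|\lambda|\|u\|_{H_0}+\|u\|_{H_1}\le C\|f\|_{H_0}.
\end{equation}
Every $u\in C_c^\infty([0,\infty))$ equals $u_\varphi$, where $\varphi$ is $x^{2/3}$ times a smooth function of compact support. Cutting $\varphi$ off near $0$ converges in the graph norm of $\mathfrak B$ on $L^2(\mathrm dx/x^2)$. This norm dominates the norm of $\cV$, by \eqref{bessel} and \eqref{lebedev}. So $\varphi\in\cV$. Whenever $L_1u\in H_0$, such a $u$ is thus the solution constructed above for $f=(\lambda-L_1)u$, and $\re(L_1u,u)_{H_0}=-\re\fa(\varphi,\varphi)\le0$.

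We return to the half-plane. If the Fourier transform of $f$ in $x_2$ has compact support in $\R\setminus\{0\}$, we solve for each $k$, with $\lambda/|k|$ in place of $\lambda$. Rescaling \eqref{halfline} and integrating in $k$ gives \eqref{flat-est}. Such $f$ are dense in $\dot X_0$. Hardy's inequality
\begin{equation}\label{hardy}
\|u/|x|\|_*\lesssim\|\nabla u\|_*
\end{equation}
and the analogue of \eqref{sup} show that $x_1^{-1/3}\dot X_0\subset L^1(\langle x\rangle^{-3}\dd x)$. So $\cR(\lambda)$ extends to $\dot X_0$, and the equation passes to the limit.

Finally, let $u\in C_c^\infty(\overline{\R^2_+})$. By Lemma \ref{lem:conormal}, $L_+u=x_1^{-1}f_1+x_1^{4/3}f_2$ with smooth $f_1,f_2$, and $f_1=\frac13G(-\frac13)u=0$ on the boundary. Hence
\begin{equation}\label{lip}
L_+u\text{ is Lipschitz continuous, and }\nabla L_+u=O(x_1^{1/3}|x|^{-4})\text{ at infinity}.
\end{equation}
In particular $L_+u\in\dot X_0$. The last two assertions follow from their counterparts on the half-line.
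\end{proof}

\subsubsection{Extension to curved fronts via localization}
We first compute $\cL$. We identify functions on $B$ and on $\Omega_0$ by means of $\Phi_0$, and we take derivatives on $\Omega_0$. Let $p_0=\Lambda w_0$ and $u_1=\cN(0)$. By Lemma \ref{lem:conormal},
\[
w_0^2\nabla p_0,\ u_1\in C^\infty+d^{4/3}C^\infty,
\]
where $C^\infty=C^\infty(\overline B)$. On the boundary, $w_0^2\nabla p_0=-V_0\nu$ and $h_1:=\gamma(u_1/e)=V_0$, where $V_0=\frac c2\alpha_0^3$.

Let $\mathbf w(u)$ be the aperture defined by \eqref{param}--\eqref{u}. By \eqref{chain}, inside the crack we have
\[
\mathbf w'(u)\dot u=\big(d^{-1/3}(\dot u+(\Gamma-\Gamma_0)\dot h^\sharp)\big)\circ\Phi^{-1},\qquad\mathbf w'(u)\cN(u)=\Div(\mathbf w^3\nabla\Lambda\mathbf w).
\]
We differentiate the second identity at $0$ in a smooth direction $u$, at an interior point, and put $\eta=\mathbf w'(0)u=d^{-1/3}u$. The derivative passes through $\Lambda$, because $\mathbf w$ is differentiable in $L^1$ and smoothly so in the interior. By the symmetry of second derivatives and the first identity,
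\[
\mathbf w''(0)[u,u_1]=d^{-1/3}\Gamma_1h^\sharp-h_1^\sharp\,\nu\cdot\nabla\eta,\qquad\Gamma_1:=\Gamma'(0)u_1\in C^\infty+d^{1/3}C^\infty .
\]
We obtain $\cL=\cA+\mathcal C$, where
\begin{equation}\label{A}
\cA u=d^{1/3}\big(\Div(w_0^3\nabla\Lambda\eta)+\beta\cdot\nabla\eta+\beta_0\eta\big),\qquad\mathcal Cu=\Gamma_1(u/e-h^\sharp),
\end{equation}
with the coefficients
\[
\beta=3w_0^2\nabla p_0+h_1^\sharp\nu\in C^\infty+d^{4/3}C^\infty,\qquad\beta_0=3\Div(w_0^2\nabla p_0)-\Gamma_1/e\in C^\infty+d^{1/3}C^\infty .
\]
On the boundary, $\beta=-2V_0\nu=c\alpha_0^3\nabla\varrho$.

By Lemma \ref{lem:spaces}, $\mathcal Cu=\Gamma_1\,d\,y$ with $\|y\|_{Y^3}\lesssim\|u\|_{X_1}$. By \eqref{sup}, the $X_0$-norm of $\mathcal Cu$ on $\{d<\delta_0\}$ is $O(\delta_0^{2/3})\|u\|_{X_1}$. So $\mathcal C\colon X_1\to X_0$ is compact by Rellich's theorem. Since $\cL\colon X_1\to X_0$ is bounded by Proposition \ref{prop:N}, so is $\cA$, and \eqref{A} holds on all of $X_1$. For smooth $u$, Lemma \ref{lem:conormal} gives $\cA u=d^{-1}f_1+d^{1/3}f_2$ with smooth $f_1,f_2$. As $\cA u\in X_0$, both $f_1$ and $f_2$ vanish on the boundary. Thus
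\begin{equation}\label{lipA}
\cA u\text{ is Lipschitz continuous for every }u\in C^\infty(\overline B).
\end{equation}

\emph{Local models.} For $\xi\in\partial\Omega_0$, choose a conformal map $\Psi\colon\R^2_+\to\Omega_0$ with $\Psi(0)=\xi$, and let $j=|\Psi'|$. In this chart we represent $\eta$ by $u=x_1^{1/3}\eta\circ\Psi$. On bounded half-discs, this changes the norms of $X_0$ and $X_1$ only to equivalent ones. For $u$ supported in such a half-disc, and $\eta=x_1^{-1/3}u$, we have
\begin{equation}\label{chart}
\begin{gathered}
\cA u=x_1^{1/3}\big(j^{-2}\Div(m\,j^3x_1^2\nabla p)+\tilde\beta\cdot\nabla\eta+\beta_0\eta\big),\\
p(x)=-\frac1{2\pi}\,\mathrm{f.p.}\!\int\frac{\Theta(x,y)}{|x-y|^3}\,\eta(y)\dd y .
\end{gathered}
\end{equation}
Here $m=w_0^3/(j^3x_1^2)$ is smooth and positive. By conformality, $\Theta$ is smooth and $\Theta(x,x)=1/j(x)$. The field $\tilde\beta=(\nabla\Psi)^{-1}\beta$ is Lipschitz continuous and equals $(cm,0)$ on $\{x_1=0\}$.

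Let $m_\xi=m(0)+\chi_0(x/s)(m-m(0))$, where $\chi_0$ is a cutoff function equal to $1$ near $0$, and put $\cA_\xi=m_\xi L_+$. By \eqref{hardy}, $m_\xi-m(0)$ is a multiplier of $\dot X_0$ with norm $O(s)$. Also $L_+\cR(\lambda)=\lambda\cR(\lambda)-I$ is uniformly bounded on $\dot X_0$. For small $s$, a Neumann series therefore gives operators $\cR_\xi(\lambda)$ that satisfy \eqref{flat-est} and invert $\lambda-\cA_\xi$ in the sense of Theorem \ref{thm:flat}. Let $\dot X_1$ be the space of all $u\in\dot X_0$ for which the left-hand side of \eqref{flat-est}, with $\lambda=1$, is finite.

\begin{lemma}\label{lem:compact}
Let $\chi\in C_c^\infty(\overline{\R^2_+})$ be supported in a half-disc on which $m_\xi=m$. Then
\[
Eu=\cA(\chi u)-\chi\cA_\xi u,\qquad E'u=\cA_\xi(\chi u)-\chi\cA u
\]
define compact operators $E\colon\dot X_1\to X_0$ and $E'\colon X_1\to\dot X_0$.
\end{lemma}

\begin{proof}
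We treat $E$. The proof for $E'$ is the same, with \eqref{lip} supplying the decay at infinity.

Away from the boundary, the principal symbols of $\cA$ and $\cA_\xi$ agree on $\supp\chi$. There, $E$ is the sum of a pseudodifferential operator of order two and a smoothing operator, so it is compact into $H^1_{\rm loc}$. By Poincar\'e's inequality it suffices to prove that
\begin{equation}\label{strip}
\int_{\varrho<\delta_0}\varrho^{1/3}|\nabla Eu|^2\lesssim\delta_0^{2/3}\|u\|_{\dot X_1}^2\qquad\text{for small }\delta_0 .
\end{equation}
A part of $u$ at a fixed positive distance from the point of evaluation adds only a smooth term to the pressure. It therefore adds $O(\varrho^{1/3})\|u\|_{\dot X_1}$ to $\nabla Eu$, which is consistent with \eqref{strip}. So we may fix a cutoff function $\chi_1$, replace $u$ by $\chi_1u$, and consider only points $x_0$ near $\supp\chi$, around which $\chi_1=1$.

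Let $\ell$ be the affine function with the same mean value and mean gradient as $u$ on $2Q$. By \eqref{lip} and \eqref{lipA},
\[
[\nabla E(\chi_1\ell)]_Q\lesssim[u]_{2Q}+[\nabla u]_{2Q}.
\]
By \eqref{sup}, applied to $u$ and $\nabla u$, this contributes $O(\delta_0^{4/3})\|u\|_{\dot X_1}^2$ to \eqref{strip}.

It remains to treat $f=u-\chi_1\ell$. Let $\mathsf M$ be the maximal function of $|u|+|\nabla u|+|\nabla^2u|$ at $x_0$. In two dimensions $W^{2,1}\subset L^\infty$. So $u$ differs from an affine function by $O(s^2\mathsf M)$ on $B(x_0,s)\cap\R^2_+$, and summing over dyadic $s$ gives
\[
|f(y)|\lesssim(\delta+|y-x_0|)^2\,\mathsf M .
\]
Split $f$ into a near and a far part as before. On $2Q$, rescaled to unit size, the chart is $O(\delta)$-close to a similarity, and $\chi$ is $O(\delta)$-close to a constant. The coefficients in \eqref{chart} likewise differ from those of $\cA_\xi$ by relative errors $O(\delta)$, together with the derivatives that enter $\nabla Ef$. By Lemma \ref{lem:local}, the near part contributes to $[\nabla Ef]_Q$ at most
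\[
C\delta\big(\mathsf M+[\nabla^2u]_{2Q}+\delta[\nabla^3u]_{2Q}+\delta^2[\nabla^4u]_{2Q}\big).
\]
On the far part, each of the two operators in $\nabla E$ acts on $y_1^{-1/3}f$ through a kernel of size $\delta^{1/3}|y-x_0|^{-4}$. Their difference gains a factor $|y-x_0|$, by \eqref{chart}. The far part thus contributes at most
\[
C\delta^{1/3}\,\mathsf M\int_{|y-x_0|\le C}|y-x_0|^{-1}y_1^{-1/3}\dd y\lesssim\delta^{1/3}\,\mathsf M .
\]
Integrating over $x_0$ proves \eqref{strip}.
\end{proof}

For $\xi\in\Omega_0$ the model operator is $\cA_\xi=-m_\xi\Lambda^3\colon H^4(\R^2)\to H^1(\R^2)$. Here $m_\xi$ equals $w_0^3$ near $\xi$ and is close to a constant in the multiplier norm of $H^1(\R^2)$. The resolvent estimate follows from Plancherel's theorem and a Neumann series. The analogue of Lemma \ref{lem:compact} holds as well, since the principal symbols agree and the distant parts are smoothing.

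\begin{proof}[Proof of Proposition \ref{prop:L}]
Choose finitely many points $\xi_i\in\overline{\Omega_0}$ and corresponding cutoff functions $\chi_i$ with $\sum\chi_i^2=1$. Since $\mathcal C$ is compact, Lemma \ref{lem:compact} remains true with $\cL$ in place of $\cA$. Call the resulting operators $E_i$ and $E_i'$. By Ehrling's lemma, each of them is bounded by $\varepsilon$ times the strong norm of $u$ plus $C_\varepsilon$ times the weak norm, for any $\varepsilon>0$. We have
\[
(\lambda-\cL)\sum_i\chi_i\cR_{\xi_i}(\lambda)(\chi_if)=f-\sum_iE_i\cR_{\xi_i}(\lambda)(\chi_if).
\]
The last sum has norm at most $(C\varepsilon+C_\varepsilon/|\lambda|)\|f\|_{X_0}$. Hence $\lambda-\cL\colon X_1\to X_0$ is onto if $\re\lambda$ is large. For smooth $u$,
\[
\chi_iu=\cR_{\xi_i}(\lambda)\big(\chi_i(\lambda-\cL)u-E_i'u\big).
\]
Summing over $i$ and absorbing the error terms, we obtain
\[
|\lambda|\|u\|_{X_0}+\|u\|_{X_1}\le C\|(\lambda-\cL)u\|_{X_0}\qquad\text{for }\re\lambda\ge\lambda_0 .
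\]
By density this holds on $X_1$, which proves the claim in the Hilbert spaces.

By Lemma \ref{lem:wiener}, the map
\[
\theta\mapsto R_\theta(\lambda-\cL)^{-1}R_{-\theta}=(\lambda-R_\theta\cL R_{-\theta})^{-1}
\]
is $C^2$ with values in $L(X_0,X_1)$, with bounds that are uniform in $\lambda$. Its $k$-th Fourier coefficient has norm $O(\langle k\rangle^{-2})$ and shifts the index of pure modes by $k$. Summing over $k$ shows that $(\lambda-\cL)^{-1}\colon\bX_0\to\bX_1$ is uniformly bounded.
\end{proof}

\end{document}
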